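\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tight}{\mathrm{tight}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathsf{N}}
\newcommand{\jj}{\mathbf{j}}

\title{\bfseries Intersection Points of Closed Geodesics\\ and Quasimodular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count, up to the mapping class group, the filling multi-geodesics with exactly $k$ intersection points on a hyperbolic surface of genus $g$ with $n$ cusps. The generating function is an explicit quasimodular form divided by $\prod_j(1-q^j)^{6g-6+3n}$. At $q=0$ this form is the Euler characteristic of moduli space, and its growth as $q\to1$ is given by the Weil--Petersson volume.
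\end{abstract}

\tableofcontents

\section{Introduction}

Fix a complete oriented hyperbolic surface $X$ of finite area, with genus $g$ and $n$ cusps. By a \emph{multi-geodesic} we mean a finite sum $\gamma=\sum m_j\gamma_j$ of primitive unoriented closed geodesics with positive integer coefficients. Torkaman \cite{Tor} proved that the intersection points of the multi-geodesic made of all closed geodesics of length $\le T$ become equidistributed in $X$, and found how their number grows with $T$. Here we prescribe the number of intersection points instead of the length, and ask in how many ways closed geodesics can be arranged so as to produce them. We answer this exactly, for every number of points and every $X$.

The number of intersection points of $\gamma$ is
\begin{equation}
k(\gamma):=\tfrac12\, i(\gamma,\gamma),
\end{equation}
where $i$ is the bilinear intersection form of \cite{Bon}. Thus a transverse crossing between a branch of $\gamma_j$ and a branch of $\gamma_l$ is counted $m_jm_l$ times. We call $\gamma$ \emph{filling} if its complement consists of disks and once-punctured disks.

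Let $\Mod(X)$ be the group of orientation-preserving mapping classes that fix each cusp. For $k\ge1$, put
\begin{equation}
a_{g,n}(k):=\sum_{\gamma}\frac{1}{|\Stab(\gamma)|},
\end{equation}
where $\gamma$ runs over the $\Mod(X)$-orbits of filling multi-geodesics with $k(\gamma)=k$. Write $\chi(\MM_{g,n})$ for the orbifold Euler characteristic of moduli space. A \emph{quasimodular form of weight $\le w$} is a polynomial over $\QQ$ in the Eisenstein series $E_2,E_4,E_6$, all of whose monomials have weight $\le w$.

Our main theorem evaluates the numbers $a_{g,n}(k)$.

\begin{Thm}\label{thm:main}
Whenever $2g-2+n>0$, we have
\begin{equation}\label{eq:main}
\chi(\MM_{g,n})+\sum_{k\ge1}a_{g,n}(k)\,q^k=\frac{R_{g,n}(q)}{\prod_{j\ge1}(1-q^j)^{6g-6+3n}},
\end{equation}
where $R_{g,n}$ is a quasimodular form of weight $\le 6g-6+2n$. It is given by the finite sum \eqref{eq:R}.
\end{Thm}

For small surfaces the formulas are short. Let $p_c(k)$ be the number of partitions of $k$ into parts of $c$ colors. Let $S_{2j}:=\sum_{r,s\ge1}r^{2j-1}q^{rs}$, which is a rational multiple of $E_{2j}-1$.

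\begin{Cor}\label{cor:examples}
On the once-punctured torus and the four-punctured sphere, we have
\begin{equation}
a_{1,1}(k)=\frac{2k-1}{12}\,p_3(k),\qquad a_{0,4}(k)=(k-1)\,p_6(k).
\end{equation}
On the closed surface of genus two, we have
\begin{equation}\label{eq:genus2}
R_{2,0}=-\frac1{240}+\frac{139}{2160}S_2-\frac{41}{864}S_4+\frac{7}{864}S_6-\frac{311}{720}S_2^2+\frac{13}{36}S_2S_4+\frac{191}{180}S_2^3 .
\end{equation}
\end{Cor}

The count also recovers the Weil--Petersson volume $V_{g,n}=\int_{\overline{\MM}_{g,n}}e^{2\pi^2\kappa_1}$.

\begin{Cor}\label{cor:wp}
As $\lambda\to0^+$, we have
\begin{equation}
\lambda^{6g-6+2n}\,R_{g,n}(e^{-\lambda})\to 2^{3-2g-n}\,V_{g,n}.
\end{equation}
\end{Cor}

\paragraph{Idea of the proof.}
The argument splits in two.

\begin{itemize}
\item \emph{Part $1$:} We trade multi-geodesics for arbitrary graphs with vertices of even degree. Being in minimal position is a global condition on a drawing of curves, and one multi-geodesic has many minimal drawings. Both difficulties are absorbed by a weight at each vertex that depends only on its degree. For closed surfaces the statement is the following.

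\begin{Thm}\label{thm:spectrum}
There are series $t_2,t_4,\ldots\in q\ZZ[[q]]$ such that, for every closed $X$ and every filling multi-geodesic $\gamma$ on $X$,
\begin{equation}
\sum_G\ \prod_{v}t_{\deg v}=q^{k(\gamma)}.
\end{equation}
The sum is over the isotopy classes of graphs $G\subset X$, with even degrees and disk faces, such that the least number of edges crossed by a curve homotopic to $c$ is $i(\gamma,c)$ for every closed curve $c$.
\end{Thm}

The version with cusps and boundary is Theorem \ref{thm:identity}. Because the identity holds for each length spectrum separately, we may prove it by cutting $X$ along a fixed curve or system of arcs, and divide by the mapping class group afterwards.

We show that both sides obey the same gluing formula. For graphs, the reason is that the shortest positions of a cut form a convex subset of a product of trees (\S\ref{sec:cuts}). For curves, it is a cancellation that appears when a train track is split repeatedly (\S\ref{sec:tracks}). By cutting, everything reduces to one condition for each even degree, and these conditions define the weights (\S\ref{sec:weights}).

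\item \emph{Part $2$:} We sum the weights over all graphs. The sum is expressed through Norbury's lattice point polynomials, and the weights turn out to be the coefficients of a theta function. Jacobi's triple product then gives \eqref{eq:main}. See \S\ref{sec:modular}.
\end{itemize}

\paragraph{Remarks.}
\begin{itemize}
\item Mirzakhani \cite{Mir} and Erlandsson--Souto \cite{ES} count the members of one orbit by length. For the number of orbits of single curves, Aougab and Souto \cite{AS}, improving on Sapir, gave upper and lower bounds exponential in $\sqrt k$. Cahn--Fanoni--Petri \cite{CFP} treat fixed $k$ in large genus, and Mondal \cite{Mon} treats filling systems with $k=2g-1$. Parlier \cite{Par} uses partitions to bound the number of multi-geodesics of bounded length and bounded intersection number. We know of no exact formula for all $k$ in the literature. The closest analogue of Theorem \ref{thm:main} is the quasimodularity of counts of torus covers \cite{EO}.

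\item Theorem \ref{thm:main} allows several components and multiplicities, and weights each orbit by its symmetries. We do not obtain a formula for single closed geodesics.

\item Schrijver \cite{Sch} showed that a graph with even degrees has the length spectrum of some system of closed curves. On the disk, the relation between boundary distances of weighted planar maps and chord diagrams weighted by their crossings was found by Budd \cite{Bud}. We claim no novelty for that case, and prove it because our induction starts there.

\item The $t_d$ are the couplings of the matrix model for the double-scaled SYK model introduced in \cite{JKMS}. Okuyama \cite{Oku} defined discrete Weil--Petersson volumes from this model. Their relation to $q$-zeta values and their limit as $q\to1$ are studied in \cite{DN2,DN3,GMM}, and Part $2$ is a form of that computation. The new point is that the model counts geodesics, in every genus. See also \S\ref{sec:boundary}.

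\item Cutting maps along shortest curves, and the word \emph{tight}, come from map enumeration \cite{BGM}. Lemma \ref{lem:euler} is in the spirit of the contractibility of the Kakimizu complex \cite{PS}, and its proof uses Stallings' method of pulling back midpoints of a tree. The sum $P_N$ of \S\ref{sec:tracks} is the $q$-symmetrizer of \cite{BS}. Detecting crossings by following parallel strands until they diverge goes back to Birman--Series and Cohen--Lustig \cite{CL}.
\end{itemize}

\section{Profiles}\label{sec:profiles}

This section puts graphs and multi-geodesics on a common footing and states the identity between them. Standard facts about isotopy, such as the bigon criterion and the Alexander method, can be found in \cite{FM}.

Let $\Sigma$ be a compact connected oriented surface with fundamental group $\Gamma$, and let $B\subset\partial\Sigma$ be a finite set of \emph{legs}. A tilde denotes the preimage in the universal cover. We are interested in two cases.
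\begin{enumerate}
\item $\Sigma$ is \emph{bordered}: either it is a disk, or $\partial\Sigma\ne\emptyset$ and every boundary circle contains a leg. Then $\Mod(\Sigma)$ is the mapping class group relative to $\partial\Sigma$.
\item $\Sigma$ is the \emph{core} of $X$, obtained by removing small open horoball neighborhoods of the cusps. Then $B=\emptyset$ and $\Mod(\Sigma):=\Mod(X)$.
\end{enumerate}

A \emph{graph} is a finite graph $G$ embedded in $\Sigma$, with $G\cap\partial\Sigma=B$, such that exactly one edge ends at each leg and every vertex has positive even degree. Legs do not count as vertices, and circles without vertices are allowed. Graphs are taken up to isotopy relative to $\partial\Sigma$. The \emph{faces} of $G$ are the components of $\Sigma\setminus G$. We call $G$ \emph{cellular} if each face is simply connected or, in the case of the core, a collar of a boundary circle.

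A \emph{cut} is a compact properly embedded $1$-manifold $c\subset\Sigma$ that avoids $B$ and has no null-homotopic circles. A \emph{position} of $c$ is a cut isotopic to $c$ relative to its endpoints that avoids the vertices of $G$ and is transverse to the edges. Two positions are identified if they are isotopic through positions. The \emph{length} $\ell_G(c)$ is the least number of points in which a position meets $G$, and a position that attains it is \emph{minimal}.

Cutting $\Sigma$ along a position gives \emph{pieces}, on which the points of $c\cap G$ become legs. Each component of $c$ leaves two \emph{windows} on the boundary of the pieces. A window is \emph{tight} if the cut running parallel to it has length, in its piece, equal to the number of legs on the window.

\begin{Lemma}\label{lem:tight}
A position $c$ is minimal if and only if all its windows are tight. In that case every component $c_1$ of $c$ meets $G$ in exactly $\ell_G(c_1)$ points.
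\end{Lemma}

\begin{proof}
If a window is not tight, its component can be shortened inside the piece. So suppose that all windows are tight. It is enough to prove the last assertion.

Among the minimal positions of a parallel copy of $c_1$, choose $c'$ transverse to $c$ and meeting it as few times as possible. If they meet, they bound a bigon inside one piece. By tightness, its side on $c$ meets $G$ no more often than its side on $c'$. Pushing $c'$ across the bigon then contradicts our choice. Hence $c'$ is disjoint from $c$, and it bounds a rectangle or an annulus together with $c_1$. Any components of $c$ in between are parallel circles. Going from $c'$ to $c_1$, tightness shows that each curve meets $G$ no more often than the previous one.
\end{proof}

The \emph{length spectrum} of $G$ assigns to each homotopy class of closed curves, or of paths with endpoints in $\partial\Sigma\setminus B$, the least number of times a representative avoiding the vertices crosses $G$. The \emph{profile} $[G]$ consists of the following data:
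\begin{itemize}
\item the length spectrum and the lengths of all connected cuts;
\item the number of components of $G$ and the partition of $B$ that they induce.
\end{itemize}

\begin{Lemma}\label{lem:profile}
\begin{enumerate}
\item The profile of a graph is determined by the profiles of its pieces.
\item The profile determines whether a window is tight and whether a graph is cellular.
\item The stabilizer in $\Mod(\Sigma)$ of the length spectrum of a cellular graph is finite. It is trivial if $\Sigma$ is bordered.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) This is clear for the data on components. To compute a length, take a representative transverse to the windows, minimize each of its parts in its piece, and then minimize over the representatives. For a cut, Lemma \ref{lem:tight} shows that the parts can be minimized simultaneously while staying disjoint.

(2) Tightness is defined in terms of lengths. On a bordered surface, $G$ is cellular exactly when every component contains a leg and every circular cut has positive length. On the core, $G$ is cellular exactly when it is connected and every connected cut of length zero is parallel to the boundary. Indeed, under these conditions every circle in a face bounds a disk or a collar, and this disk or collar cannot contain a component of $G$. The converse is immediate.

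(3) Only finitely many simple closed curves, and finitely many simple arcs with given endpoints in the bordered case, can be drawn with a bounded number of crossings with $G$. The stabilizer permutes them, so it is finite by the Alexander method. The mapping class group of a bordered surface is torsion-free.
\end{proof}

A \emph{curve system} is a finite multiset of unoriented homotopy classes, consisting of primitive nontrivial closed curves and of arcs that pair off the legs. A graph whose vertices have degree $4$ splits into \emph{strands}, which go straight through each vertex. It is a \emph{taut diagram} if, in the universal cover, every strand is an embedded line or arc and any two strands meet at most once.

Every curve system $\gamma$ has a taut diagram. To get one, draw it by geodesics in a hyperbolic metric with strictly convex boundary, separate parallel copies, and perturb away the multiple points. Conversely, the strands of a taut diagram form a curve system, since a proper power would have two lifts crossing infinitely often. Two lifted strands cross exactly when their ends are linked. So the number of vertices depends only on $\gamma$, and we denote it by $k(\gamma)$.

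\begin{Lemma}\label{lem:taut}
All taut diagrams of $\gamma$ have the same profile $[\gamma]$. The length of a connected cut, closed curve or path $c$ is the number of lifted strands whose ends are separated by a lift of $c$, counted modulo the stabilizer of that lift.
\end{Lemma}

\begin{proof}
The data on components are determined by the linking of ends. The stated number is clearly a lower bound for the length.

Let $c$ be a connected cut in minimal position, and suppose that a lift of $c$ meets a strand twice. Take an innermost bigon between a lift $c_0$ and a strand. No lift of $c$ enters it, and a strand that enters it crosses from one side to the other. Let $U$ be the union of its translates under the stabilizer of $c_0$. Since two strands meet at most once, $U$ is disjoint from its other translates. We can therefore push $c$ across the image of $U$, and this shortens $c$. So each lift meets each strand at most once, and the lower bound is attained.

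For a closed curve or path, apply the same argument in the corresponding annular or universal cover, where a shortest representative can be taken to be simple.
\end{proof}

In particular, a window is tight for $\gamma$ exactly when no arc of $\gamma$ is homotopic into it. We call $\gamma$ \emph{filling} if $[\gamma]$ is cellular. On the core, a peripheral curve crosses nothing, so the filling curve systems are exactly the nonempty filling multi-geodesics. The two meanings of $k(\gamma)$ agree for them.

By \emph{weights} we mean series $t_2,t_4,\ldots\in q\ZZ[[q]]$ that tend to $0$ in the $q$-adic topology. Put $w(G):=\prod_v t_{\deg v}$, and define formal sums of profiles by
\begin{equation}
A_\Sigma:=\sum_{G\text{ cellular}}w(G)\,[G],\qquad Z_\Sigma:=\sum_{\gamma\text{ filling}}q^{k(\gamma)}\,[\gamma].
\end{equation}
Modulo any power of $q$, each sum runs over finitely many $\Mod(\Sigma)$-orbits. By Lemma \ref{lem:profile}(3), the coefficient of each profile is a well-defined power series.

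\begin{Thm}\label{thm:identity}
There are weights such that $A_\Sigma=Z_\Sigma$ for every bordered surface and every core.
\end{Thm}

\paragraph{The gluing formula.}
A \emph{standard cut} $\beta=\bigcup_e\beta_e$ is one of the following:
\begin{itemize}
\item[(a)] one arc, if $\Sigma$ is a disk;
\item[(b)] disjoint arcs that cut $\Sigma$ into one disk, if $\partial\Sigma\ne\emptyset$ and $\Sigma$ is not a disk;
\item[(c)] one essential separating circle, if $\Sigma$ is closed.
\end{itemize}
Fix nonnegative integers $N=(N_e)$, with $N\ge1$ in case (c). Let $\Sigma'$ be the union of the pieces, with $N_e$ legs on both windows of $\beta_e$. Let $Q_e=\beta_e\times[0,1]$ be a \emph{band}, with a window carrying $N_e$ legs at each end. All these surfaces are bordered.

Let $F$ stand for $A$ or $Z$. We write $F^N_\Sigma$ for the part of $F_\Sigma$ in which each $\beta_e$ has length $N_e$. We write $F^{\tight}_{\Sigma'}$ and $F^{\tight}_{Q_e}$ for the parts in which all windows are tight, taking the product over the components of $\Sigma'$. By Lemma \ref{lem:profile}(1), gluing extends multilinearly to sums of profiles. We denote it by juxtaposition.

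Along a circle, gluings that differ by a rotation must be counted only once. Let $\rho$ be the graph without vertices in the annulus that shifts every leg by one step, and put $\Omega:=\sum_{j\in\ZZ}\rho^j$. Since $\rho^{N}$ acts as a Dehn twist, $\rho$ acts freely on cellular profiles. Hence a sum $x$ with $x\rho=x$ can be written as $x^\circ\Omega$. If also $\rho y=y$, then
\[
x*y:=x^\circ y
\]
does not depend on the choice of $x^\circ$. This product is associative and has unit $\Omega$. Along an arc, we let $*$ be ordinary gluing and $\Omega$ the graph made of $N_e$ parallel edges.

In both cases the terms of $F^{\tight}_{Q_e}$ without vertices add up to $\Omega$, and the others are divisible by $q$. So there is an inverse
\begin{equation}\label{eq:inverse}
\bigl(F^{\tight}_{Q_e}\bigr)^{-1}=\sum_{j\ge0}(-1)^j\bigl(F^{\tight}_{Q_e}-\Omega\bigr)^{*j}.
\end{equation}
The \emph{gluing formula} is
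\begin{equation}\label{eq:glue}
F^N_\Sigma=\text{the cellular part of }\ F^{\tight}_{\Sigma'}*\prod_e\bigl(F^{\tight}_{Q_e}\bigr)^{-1},
\end{equation}
where each band is inserted between the two windows of $\beta_e$.

The right side converges. In cases (a) and (b) it is a finite sum modulo each power of $q$. In case (c) it is, modulo each power of $q$, a finite combination of sums over orbits of the stabilizer of $\beta$, and Lemma \ref{lem:profile}(3) applies. The same remark justifies the rearrangements made below. Note also that cutting a cellular graph along parallel copies of $\beta$ gives cellular pieces, because faces are cut along arcs and every collar is cut open. So terms that are not cellular may be discarded at any stage.

\section{Minimal cuts}\label{sec:cuts}

In this section we prove the gluing formula for graphs.

\begin{Prop}\label{prop:A}
For any weights, the sums $A_\Sigma$ satisfy \eqref{eq:glue}.
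\end{Prop}

A graph usually has many minimal positions of $\beta$, and the inverse in \eqref{eq:glue} corrects for this. For a vector $\jj=(j_e)$ of nonnegative integers, let $\beta^{\jj}$ consist of $j_e+1$ parallel copies of each $\beta_e$, and put $|\jj|=\sum j_e$. Given $G$, let $\mathcal P_{\jj}$ be the set of minimal positions of $\beta^{\jj}$ that have a vertex of $G$ in each of the $|\jj|$ bands between consecutive copies.

\begin{Lemma}\label{lem:euler}
For every cellular graph $G$, we have
\begin{equation}\label{eq:euler}
\sum_{\jj}(-1)^{|\jj|}\,|\mathcal P_{\jj}|=1.
\end{equation}
\end{Lemma}

\begin{proof}
Let $T$ be the tree dual to $\widetilde\beta$. Its vertices are the components of $\widetilde\Sigma\setminus\widetilde\beta$, and it has one edge for each lift of each $\beta_e$. Identify each edge with $[0,1]$, equivariantly. Let $\mathcal F$ be the space of $\Gamma$-equivariant maps $f$ from the vertices and legs of $\widetilde G$ to $T$ that send each leg to the component containing it. Then $\mathcal F$ is a product of copies of $T$, one for each vertex of $G$. Put
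\[
L(f):=\sum_{xy}d_T\bigl(f(x),f(y)\bigr),
\]
where the sum is over one lift of each edge of $G$. Since the distance in a tree is convex, $L$ is convex along the geodesics of $\mathcal F$.

We divide $\mathcal F$ into cells. Say that $f$ has \emph{type} $\jj$ if, on the edges dual to $\beta_e$, it takes exactly $j_e$ distinct values in $(0,1)$. These values divide each such edge into segments of lengths $s_{e,0},\dots,s_{e,j_e}$, which add up to $1$. Varying these lengths sweeps out an open cell of dimension $|\jj|$. Its closure is a product of simplices, on which $L$ is affine.

The subdivided tree is the tree dual to $\beta^{\jj}$. So a position $c=\bigcup c_{e,i}$ of $\beta^{\jj}$ with a vertex in each band defines a cell of type $\jj$: send each vertex of $\widetilde G$ to the component of $\widetilde\Sigma\setminus\widetilde c$ that contains it. An edge of $\widetilde G$ crosses every lift that separates its endpoints. Hence on this cell
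\begin{equation}\label{eq:Lbound}
L(f)\le\sum_{e,i}s_{e,i}\,|c_{e,i}\cap G|.
\end{equation}
If $c$ is minimal, the right side equals $\ell_G(\beta)$ by Lemma \ref{lem:tight}.

\medskip
\emph{Step $1$: We have $L\ge\ell_G(\beta)$, and every cell on which equality holds comes from a minimal position.}
Let $f$ have type $\jj$. Extend it to an equivariant map $\hat f:\widetilde\Sigma\to T$ as follows. Send edges to geodesics. On $\partial\widetilde\Sigma$, use the collapsing map $\widetilde\Sigma\to T$ that sends the lifts of $\beta^{\jj}$ to the midpoints of the segments. Then extend over the faces, which is possible as $T$ is contractible, and make $\hat f$ transverse to the midpoints.

The preimages of the midpoints project to disjoint compact $1$-manifolds $c_{e,i}\subset\Sigma$, and
\[
L(f)=\sum_{e,i}s_{e,i}\,|c_{e,i}\cap G|.
\]
Each $c_{e,i}$ has a component isotopic to the $i$-th copy of $\beta_e$. In cases (a) and (b), this component is its only arc, which lifts to an arc with the correct endpoints. The other components are null-homotopic circles, since $\Gamma$ acts freely on $T$. In case (c), $\hat f$ is equivariantly homotopic to the collapsing map. So the preimage of one midpoint gives a closed $1$-manifold homologous to $\beta$ in the annular cover, and one of its components is a core circle. This proves $L(f)\ge\ell_G(\beta)$.

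If equality holds, the chosen components are minimal and all the others miss $G$. As $G$ is cellular, the others bound disks inside faces, and we delete them. A vertex $x$ now lies on the side of each remaining lift that corresponds to the side of its midpoint containing $f(x)$. Since $f$ takes every subdivision point as a value, the parallel copies come in the correct order and every band contains a vertex. We have found an element of $\mathcal P_{\jj}$ whose cell contains $f$.

\medskip
\emph{Step $2$: A cell comes from at most one minimal position.}
For a minimal position $c$, \eqref{eq:Lbound} is an equality by Step $1$. Hence each edge of $\widetilde G$ crosses exactly the lifts that separate its endpoints, once each, in the order given by the tree. So the cell determines the crossing points, and also the lift through each of them.

We claim that a lift meets each face of $\widetilde G$ in at most one arc. As these faces are simply connected, the arcs are then determined up to homotopy, and $c$ is determined up to isotopy through positions.

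Suppose that a lift meets a face in two arcs. Join them by a path in the face that crosses every arc of $\widetilde c$ at most once. This path gives a loop in the tree. So it has a subpath $\delta$, with interior disjoint from $\widetilde c$, that joins two different arcs of one lift. Between these two arcs the lift crosses $\widetilde G$, while $\delta$ does not. The faces of the pieces are simply connected, so we may assume that $\delta$ projects to an embedded arc. It is homotopic into a window, and that window is therefore not tight. This contradicts Lemma \ref{lem:tight}.

\medskip
\emph{Step $3$: Counting cells.}
The set $K$ where $L$ attains its minimum is nonempty, convex, and a union of closed cells. By Steps $1$ and $2$, its cells of type $\jj$ correspond to the elements of $\mathcal P_{\jj}$. There are finitely many of them. Indeed, $|\jj|$ is at most the number of vertices of $G$. A bounded number of disjoint arcs can be drawn in the faces in only finitely many ways, up to twists in the collars, and such twists change the isotopy class of $\beta$. So $K$ is a finite contractible complex, and \eqref{eq:euler} says that $\chi(K)=1$.
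\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A}]
Multiply \eqref{eq:euler} by $w(G)[G]$ and sum over the cellular graphs with $\ell_G(\beta_e)=N_e$ for all $e$. The right side becomes $A^N_\Sigma$.

Given $G$ and $c\in\mathcal P_{\jj}$, carry $c$ to $\beta^{\jj}$ by an isotopy and cut. We obtain a tight cellular graph in $\Sigma'$ and, for each $e$, a sequence of $j_e$ tight cellular graphs in $Q_e$, each with at least one vertex. This family is well defined up to isotopy and rotation along the circles. By Lemma \ref{lem:tight}, every such family whose union is cellular arises in this way. It arises only once, because a homeomorphism that preserves a cellular graph and is isotopic to the identity is isotopic to it through homeomorphisms preserving the graph. Weights multiply under gluing. By \eqref{eq:inverse}, the left side is therefore the right side of \eqref{eq:glue}.
\end{proof}

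\section{Train tracks}\label{sec:tracks}

In this section we prove the same formula for curve systems.

\begin{Prop}\label{prop:Z}
The sums $Z_\Sigma$ satisfy \eqref{eq:glue}.
\end{Prop}

Write $P_N$ for $Z^{\tight}$ of a rectangle with $N$ legs at each end. It is the sum of $q^{\operatorname{inv}(\sigma)}[\sigma]$ over the permutations $\sigma$ of $N$ strands. Write $D_N$ for $Z^{\tight}$ of an annulus with $N$ legs on each circle. Its terms consist of a bijection $\sigma:\ZZ\to\ZZ$ with $\sigma(i+N)=\sigma(i)+N$, together with any number of core circles.

We will insert $P_m$ and $P_m^{-1}$ as \emph{boxes} in \emph{cables} of $m$ parallel strands. Every crossing outside the boxes is given a factor $q$. A box is unchanged by a half turn. It can also be slid across a transverse strand: for a single permutation, the pictures before and after are taut diagrams of one system in a disk, so Lemmas \ref{lem:profile}(1) and \ref{lem:taut} apply.

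Let $Y$ be a bordered surface whose legs are grouped into windows, each an interval or a boundary circle. A curve system is \emph{reduced} if none of its arcs is homotopic into a window. Its \emph{shape} is the multiset of arcs and closed curves obtained by letting endpoints slide in their windows and discarding the closed curves parallel to a circular window. We need shapes in three situations, and in each they have a standard drawing by geodesics.
\begin{itemize}
\item[(i)] $Y$ is a round disk. Each window is shrunk to a point, and the arcs are chords.
\item[(ii)] $Y$ is a flat cylinder, the windows are intervals, and every arc joins the two boundary circles. Each window is shrunk to a point, and the arcs are straight segments.
\item[(iii)] $Y$ is hyperbolic with one geodesic boundary circle, which is the window. The arcs are geodesics orthogonal to the boundary.
\end{itemize}
In each case two distinct geodesics of the lifted drawing cross at most once, and they do not cross if they end on the same lift of a window.

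Perturb the drawing of a shape $\alpha$ so as to separate parallel closed curves and remove multiple crossing points. Replace each arc of multiplicity $m$ by a cable of $m$ strands carrying one box $P_m^{-1}$. Call the resulting sum of profiles $\langle\alpha\rangle$.

\begin{Lemma}\label{lem:cable}
The sum of $q^{k(\gamma)}[\gamma]$ over the reduced systems of shape $\alpha$ is obtained from $\langle\alpha\rangle$ by attaching $P_N$ to each interval window and $D_N$ to each circular window, where $N$ is the number of legs on the window.
\end{Lemma}

\begin{proof}
The strands arriving at a window form consecutive blocks, one for each end of a cable. A permutation, or a periodic bijection of $\ZZ$, factors uniquely as a permutation within the blocks followed by a map that preserves the order of each block. The numbers of crossings of the two factors add. Hence
\[
P_N=\Bigl(\bigotimes P_{m}\Bigr)P_N',\qquad D_N=\Bigl(\bigotimes P_{m}\Bigr)D_N',
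\]
where $m$ runs over the sizes of the blocks and the prime keeps only the terms that preserve the order of each block.

Each cable now carries $P_mP_m^{-1}P_m=P_m$. Expand these boxes and the primed sums. Every term is a taut diagram. Indeed, two lifted arcs that end on no common lift of a window can cross only in the drawing of $\alpha$. If they have one such lift in common, they can cross only in the factor attached there. If they have two, they lie in one cable and can cross only in its box. Closed strands stay in the drawing of $\alpha$ or in one factor $D_N'$, and each lifted strand passes through a lift of such a region at most once.

Finally, each reduced system of shape $\alpha$ occurs exactly once. The primed terms record which legs are joined to each lifted end of a cable, and how many closed curves were discarded. The box of a cable records how the legs at its two ends are matched.
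\end{proof}

A \emph{track} is a finite train track $\tau$ immersed in $\Sigma$, with only transverse double points, all away from the switches. Each switch has two sides, with at least one branch on each. The branches carry positive integer multiplicities, and the two sides of a switch $v$ have the same total $N_v$. One branch of multiplicity $1$ ends at each leg. We also allow closed loops without switches, of multiplicity $1$.

To define the \emph{value} $\langle\tau\rangle$, replace each branch of multiplicity $m$ by a cable carrying one box $P_m^{-1}$, and each switch $v$ by a box $P_{N_v}$.

A \emph{route} is an unoriented smooth path in $\tau$ that either joins legs or is closed and primitive. A \emph{decomposition} is a multiset of routes that passes over every branch as many times as its multiplicity. We call $\tau$ \emph{taut} if every route lifts to an embedded line or arc, and any two lifted routes have empty or connected intersection.

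\begin{Lemma}\label{lem:track}
If $\tau$ is taut, then every decomposition $\gamma$ of $\tau$ is a curve system, and
\begin{equation}
\langle\tau\rangle=\sum_{\gamma}q^{k(\gamma)}[\gamma].
\end{equation}
\end{Lemma}

\begin{proof}
We use induction on $\Phi(\tau):=\sum_v\binom{N_v}{2}$. Suppose first that every switch has one branch on each side. Then each component is an arc of multiplicity $1$, or a loop along which $P_m$ and $P_m^{-1}$ alternate. The boxes cancel. What remains is a taut diagram of the only decomposition.

In general, apply Lemma \ref{lem:cable} in situation (i) to the box at each switch, with one window for each incident branch. Let the multiplicities on its two sides be $(a_i)$ and $(b_j)$. The shapes that occur in $P_{N_v}$ are the nonnegative integer matrices $(c_{ij})$ with row sums $a_i$ and column sums $b_j$. Thus the switch is replaced by a sum of small tracks. Each has a new switch at the end of every incident branch, and a straight branch of multiplicity $c_{ij}$ from $i$ to $j$ whenever $c_{ij}>0$.

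Do this at all switches. An old branch of multiplicity $m$ that joined switches now carries, together with its two new switches, the product $P_mP_m^{-1}P_m=P_m$. Slide these boxes together and regard them as one switch. We obtain $\langle\tau\rangle=\sum_c\langle\tau_c\rangle$, where $c$ runs over the choices of a matrix at every switch.

A decomposition of $\tau$ determines $c$, by counting its passages through the switches. So the decompositions of $\tau$ correspond to those of all the $\tau_c$ together.

Each $\tau_c$ is taut. If two lifted routes shared a path containing a branch, then at each end of that path they now leave a common switch along different straight branches, and these do not meet again. If they shared only a switch, they now cross at most once there. Other intersections are unchanged.

Finally, a branch ending at a leg has multiplicity $1$, so
\[
\Phi(\tau_c)=\frac12\sum_v\Bigl(\sum_i\binom{a_i}{2}+\sum_j\binom{b_j}{2}\Bigr).
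\]
This is less than $\Phi(\tau)$ as soon as one side of one switch has two branches. The induction is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Z}]
Consider first cases (a) and (b). Give each leg in $B$ a window of its own, and apply Lemma \ref{lem:cable} in situation (i) to $\Sigma'$. On $\beta_e$ we find $P_{N_e}P_{N_e}^{-1}P_{N_e}=P_{N_e}$. So the product in \eqref{eq:glue} equals $\sum_\alpha\langle\tau_\alpha\rangle$, where the track $\tau_\alpha$ has a switch on each $\beta_e$ with $N_e>0$ and the chords of $\alpha$ as branches.

A lifted route follows a geodesic of the dual tree $T$. Two lifted routes with a common switch meet exactly between their first and last common switches. Two without a common switch visit at most one common disk, where they cross at most once. So $\tau_\alpha$ is taut.

Every homotopy class of arcs or closed curves has a unique sequence of crossings with $\beta$ without backtracking. Hence the decompositions of all the $\tau_\alpha$ are exactly the curve systems for which each $\beta_e$ has length $N_e$, each occurring once. Lemma \ref{lem:track} gives \eqref{eq:glue}.

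In case (c), apply Lemma \ref{lem:cable} in situation (iii) to the two pieces. The product in \eqref{eq:glue} becomes
\[
\sum_{\alpha_1,\alpha_2}\langle\alpha_1\rangle\,\bigl(D_N*D_N^{-1}*D_N\bigr)\,\langle\alpha_2\rangle=\sum_{\alpha_1,\alpha_2}\langle\alpha_1\rangle\,D_N\,\langle\alpha_2\rangle ,
\]
where $\alpha_1,\alpha_2$ are the shapes of filling systems. Now apply the lemma in situation (ii) to $D_N$, with one window for each end of a cable of $\alpha_1$ or $\alpha_2$. We obtain a sum of values of tracks. Their switches are the ends of these cables. Their branches are orthogonal geodesics in the pieces and straight segments in the annulus. Their loops are the closed geodesics in the pieces and the copies of $\beta$.

These tracks are taut. A lifted route again follows a geodesic of $T$, or stays in one lifted piece or annulus. If two lifted routes cross no common lift of the annulus, they visit at most one common region and cross at most once. Otherwise they cross a common sequence of lifts. In the pieces just before and just after this sequence, they follow distinct geodesics orthogonal to one boundary line, and these are disjoint. If the sequence has one term, they cross at most once in it. If it has more, they meet exactly between their first and last common switches.

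By the normal form in an amalgamated product, a closed curve that cannot be homotoped off $\beta$ is a unique cyclic sequence of orthogonal geodesics joined by segments across the annulus. So every filling system for which $\beta$ has length $N$ occurs exactly once as a decomposition of one of our tracks, and no other filling system occurs. Again Lemma \ref{lem:track} gives \eqref{eq:glue}.
\end{proof}

\section{Vertex weights}\label{sec:weights}

In this section we choose the weights, prove Theorems \ref{thm:identity} and \ref{thm:spectrum}, and compute the weights explicitly.

Consider a disk with $2m$ legs, where $m\ge1$. An arc with $r$ legs on one side is a \emph{shortcut} for a graph if its length is less than $\min(r,2m-r)$. A cellular graph without shortcuts is connected, and all its lengths are known. It has the same profile $\star_m$ as the graph with one vertex joined to all the legs. The only curve system with this profile consists of the $m$ diameters. So the coefficient of $\star_m$ in $Z$ is $q^{\binom m2}$.

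\begin{Lemma}\label{lem:weights}
There are weights such that, for every $m\ge1$, the coefficient of $\star_m$ in $A$ is $q^{\binom m2}$.
\end{Lemma}

\begin{proof}
The graphs with profile $\star_m$ are connected. Sorting them by their number of vertices, the coefficient is
\[
\delta_{m,1}+t_{2m}+\sum_{d>2m}c_{m,d}\,t_d+H_m(t),
\]
where the $c_{m,d}$ are integers and $H_m$ collects the graphs with at least two vertices. The equations hold modulo $q$ with $t=0$. Suppose that they have been solved modulo $q^k$, with only finitely many $t_d$ nonzero. Then $H_m(t)$ is determined modulo $q^{k+1}$. It vanishes modulo $q^{k+1}$ for large $m$, since a connected graph with at most $k$ vertices of bounded degree has boundedly many legs. The coefficients of $q^k$ in the $t_d$ must therefore satisfy a unitriangular system with finitely supported right side. We solve it by descending induction on $m$.
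\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:identity}]
Take the weights of Lemma \ref{lem:weights}. By Propositions \ref{prop:A} and \ref{prop:Z}, we have $A^N_\Sigma=Z^N_\Sigma$ whenever $A=Z$ on the pieces and the bands.

For disks we use induction on the number $2m$ of legs, the case $m=0$ being trivial. The coefficients of $\star_m$ agree by our choice. Any other cellular profile has a shortcut $\beta$, of some length $N<\min(r,2m-r)$. The pieces have $r+N$ and $2m-r+N$ legs, and the band has $2N$. All three numbers are less than $2m$, so the coefficients of this profile agree too.

For any other surface with nonempty boundary, a cut of type (b) reduces the claim to disks. For a closed surface, a cut of type (c) has positive length for every cellular profile, and it reduces the claim to two bordered surfaces and a bordered annulus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectrum}]
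Add up the coefficients in Theorem \ref{thm:identity} over the profiles whose length spectrum is $i(\gamma,\cdot)$. The sum converges by Lemma \ref{lem:profile}(3). By Lemma \ref{lem:taut}, a multi-geodesic $\gamma'$ has length spectrum $i(\gamma',\cdot)$. On a closed surface this function determines $\gamma'$ \cite{Ota}. So only $\gamma$ contributes on the side of $Z$.
\end{proof}

To describe the weights, put $V(x):=x^2/2-\sum_d t_dx^d/d$.

\begin{Prop}\label{prop:theta}
With $x\sqrt{1-q}=z+z^{-1}$, we have
\begin{equation}\label{eq:V}
V'(x)=\sqrt{1-q}\,\sum_{j\ge0}(-1)^jq^{\binom{j+1}2}\bigl(z^{2j+1}+z^{-2j-1}\bigr).
\end{equation}
\end{Prop}

\begin{proof}
Let $\mu_r$ be the total weight of the cellular graphs in a disk with $r$ legs, and put $W:=\sum_{r\ge0}\mu_rx^{-r-1}$. The edge at the first leg ends either at another leg or at a vertex. This gives Tutte's equation
\[
\mu_{r+1}=\sum_{i+j=r-1}\mu_i\mu_j+\sum_d t_d\,\mu_{r+d-1}.
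\]
Equivalently, $V'W-W^2$ is a polynomial in $x$ modulo each power of $q$.

By Theorem \ref{thm:identity}, $\mu_{2m}$ counts chord diagrams by their crossings. The Touchard--Riordan formula \cite{Rio} states that this count is
\[
\mu_{2m}=(1-q)^{-m}\sum_{j=0}^m(-1)^jq^{\binom{j+1}2}\,\frac{2j+1}{2m+1}\binom{2m+1}{m-j}.
\]
By Lagrange inversion, $\frac{2j+1}{2m+1}\binom{2m+1}{m-j}$ is the coefficient of $(z+z^{-1})^{-2m-1}$ in $z^{-2j-1}$. Hence
\[
W=W(z)=\sqrt{1-q}\,\sum_{j\ge0}(-1)^jq^{\binom{j+1}2}z^{-2j-1}.
\]
This lies in the integral domain $\QQ[z,z^{-1}][[q]]$. Both $V'$ and $V'W-W^2$ are invariant under $z\mapsto z^{-1}$, so
\[
\bigl(W(z)-W(z^{-1})\bigr)\bigl(V'-W(z)-W(z^{-1})\bigr)=0.
\]
The first factor is nonzero, and \eqref{eq:V} follows.
\end{proof}

\section{Quasimodularity}\label{sec:modular}

This section completes the proof of Theorem \ref{thm:main} and its corollaries.

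A \emph{map} is a graph, with no condition on its degrees, embedded in a closed oriented surface with disk faces. Maps are taken up to orientation-preserving homeomorphism and counted with weight $1/|\Aut|$. We use the following facts from \cite{Nor1}, \cite{Nor2} and \cite[Prop.~2.8]{DN1}.

\begin{Thm}[Norbury, Do--Norbury]\label{thm:norbury}
For $r\ge1$ and $2g-2+r>0$, there is a symmetric polynomial $\NN_{g,r}\in\QQ[b_1^2,\dots,b_r^2]$, of degree $3g-3+r$ in the squares, with the following properties.
\begin{enumerate}
\item Let $m\ge1$ and let $b_1,\dots,b_m$ be positive and even. Then $\NN_{g,n+m}(0^n,b_1,\dots,b_m)$ counts the maps of genus $g$ with $m$ labeled faces of degrees $b_i$, with $n$ distinct labeled vertices, and with no unlabeled vertex of degree $1$.
\item $\NN_{g,r}(0,\dots,0)=\chi(\MM_{g,r})$.
\item $\NN_{g,r+1}(\mathbf b,2)-\NN_{g,r+1}(\mathbf b,0)=(2g-2+r)\,\NN_{g,r}(\mathbf b)$.
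\item If $\sum d_i=3g-3+r$, the coefficient of $\prod b_i^{2d_i}$ is $2^{-(5g-6+2r)}\int_{\overline{\MM}_{g,r}}\prod\psi_i^{d_i}/d_i!$.
\end{enumerate}
\end{Thm}

For $g\ge2$, put $\NN_{g,0}:=\chi(\MM_{g,0})$. Then (3) also holds for $r=0$, since $\NN_{g,1}(2)=0$ by (1) and $\chi(\MM_{g,1})=(2-2g)\chi(\MM_{g,0})$.

Define a linear functional $\Lambda$ on $\QQ[b^2]$ by comparing the powers of $z$ in
\begin{equation}\label{eq:Lambda}
\Lambda\Bigl(\cosh\frac{bz}{2}\Bigr)=(\cosh z-1)\Bigl(1-\exp\Bigl(-2\sum_{j\ge1}S_{2j}\frac{z^{2j}}{(2j)!}\Bigr)\Bigr).
\end{equation}
Let $\Lambda^m$ denote $\Lambda$ applied in each of the variables $b_1,\dots,b_m$. The form in Theorem \ref{thm:main} is
\begin{equation}\label{eq:R}
R_{g,n}:=\sum_{m=0}^{3g-3+n}\frac1{m!}\,\Lambda^m\,\NN_{g,n+m}(0^n,b_1,\dots,b_m).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:Lambda}, $\Lambda$ kills $1$ and $b^2$, and $\Lambda(b^{2d})$ is quasimodular of weight $\le 2d-2$. Since $\NN_{g,n+m}$ has degree $3g-3+n+m$, each term of \eqref{eq:R} is quasimodular of weight $\le6g-6+2n$. For the same reason, the terms with $m>3g-3+n$ would vanish. It remains to prove \eqref{eq:main}.

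\medskip
\emph{Passing to orbits.}
Apply Theorem \ref{thm:identity} to the core of $X$. Divide the coefficient of each cellular profile by the order of its stabilizer, and sum over the $\Mod(X)$-orbits of profiles. By the orbit-stabilizer theorem,
\begin{equation}\label{eq:orbits}
\sum_{k\ge1}a_{g,n}(k)\,q^k=\sum_G\frac{w(G)}{|\Aut(G)|}.
\end{equation}
Here $G$ runs over the maps of genus $g$ with even vertex degrees and $n$ distinct labeled faces. We used that the stabilizer of a cellular graph in $\Mod(X)$ is the automorphism group of this labeled map.

\medskip
\emph{Rescaling.}
Define new weights by $V(y/\sqrt{1-q})=y^2/2-\sum_d\tilde t_dy^d/d$. Thus $1-\tilde t_2=(1-t_2)/(1-q)$, and $\tilde t_d=(1-q)^{-d/2}t_d$ for $d>2$. As $2g-2+n>0$, no map in \eqref{eq:orbits} is a circle. So each is obtained from a map without vertices of degree $2$ by subdividing edges. Summing over the subdivisions gives a factor $(1-t_2)^{-1}$ for each edge. The number of edges is half the sum of the degrees, so replacing $t$ by $\tilde t$ does not change \eqref{eq:orbits}.

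\medskip
\emph{Pruning.}
Pass to the dual map. It has $n$ labeled vertices, and a face of degree $d$ has weight $\tilde t_d$. Delete unlabeled vertices of degree $1$, with their edges, until none is left. A face of degree $b$ of the result comes from a face of degree $d$ by planting trees in its corners, and there are $\frac bd\binom{d}{(d-b)/2}$ ways to do this. Its total weight is therefore
\[
u_b:=\sum_d\frac bd\binom{d}{(d-b)/2}\,\tilde t_d .
\]
With $y=z+z^{-1}$, this says that $\sum_d\tilde t_dy^d/d$ and $\sum_{b>0}u_b(z^b+z^{-b})/b$ differ by a constant. Differentiating, we get
\[
\sum_{b>0}u_b(z^b-z^{-b})=(z-z^{-1})\sum_d\tilde t_dy^{d-1}.
\]
Proposition \ref{prop:theta} now gives
\begin{equation}\label{eq:u}
u_{2j}=\delta_{j,1}+(-1)^j\Bigl(q^{\binom j2}+q^{\binom{j+1}2}\Bigr),\qquad j\ge1.
\end{equation}
For $p\in\QQ[b^2]$, put $U(p):=\sum_{j\ge1}u_{2j}\,p(2j)$. By Theorem \ref{thm:norbury}(1) and (2), the left side of \eqref{eq:main} equals
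\begin{equation}\label{eq:U}
\sum_{m\ge0}\frac1{m!}\,U^m\,\NN_{g,n+m}(0^n,b_1,\dots,b_m).
\end{equation}

\medskip
\emph{The triple product.}
Put $\Delta(p):=p(2)-p(0)$ and $\varphi:=\prod_{j\ge1}(1-q^j)$. By \eqref{eq:u},
\[
U(p)=\Delta(p)+\sum_{j\in\ZZ}(-1)^jq^{j(j-1)/2}\,p(2j).
\]
Jacobi's triple product gives
\begin{align*}
\sum_{j\in\ZZ}(-1)^jq^{j(j-1)/2}\cosh jz
&=(1-\cosh z)\,\varphi\prod_{s\ge1}(1-q^se^z)(1-q^se^{-z})\\
&=(1-\cosh z)\,\varphi^3\exp\Bigl(-2\sum_{j\ge1}S_{2j}\frac{z^{2j}}{(2j)!}\Bigr).
\end{align*}
Since $\Delta(\cosh(bz/2))=\cosh z-1$, comparison with \eqref{eq:Lambda} shows that
\[
U=(1-\varphi^3)\,\Delta+\varphi^3\Lambda .
\]
Both terms are divisible by $q$, so we may expand \eqref{eq:U} as
\[
\sum_{m,r\ge0}\frac{\varphi^{3m}(1-\varphi^3)^r}{m!\,r!}\,\Lambda^m\Delta^r\,\NN_{g,n+m+r}.
\]
Put $h=2g-2+n+m$. By Theorem \ref{thm:norbury}(3),
\[
\Delta^r\NN_{g,n+m+r}=h(h+1)\cdots(h+r-1)\,\NN_{g,n+m}.
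\]
The sum over $r$ is thus a binomial series, with value $\varphi^{-3h}$. We are left with $\varphi^{-3(2g-2+n)}R_{g,n}$, which proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
We have $\Lambda(b^4)=192S_2$. By Theorem \ref{thm:norbury}(4), the coefficient of $b_1^4$ is $1/384$ in $\NN_{1,2}$ and $1/32$ in $\NN_{0,5}$. Hence $R_{1,1}=-\frac1{12}+\frac12S_2$ and $R_{0,4}=-1+6S_2$. The first two formulas follow from $\varphi^{-c}=\sum p_c(k)q^k$ and $q\frac{d}{dq}\varphi^{-c}=cS_2\varphi^{-c}$.

In genus two we use the polynomial
\[
\NN_{2,1}(b)=\frac{(b^2-4)(b^2-16)(b^2-36)(5b^2-32)}{8847360}
\]
from \cite{Nor1}, and the values $\int_{\overline{\MM}_{2,2}}\psi_1^2\psi_2^3=29/5760$ and $\int_{\overline{\MM}_{2,3}}\psi_1^2\psi_2^2\psi_3^2=7/240$. Write the last factor in \eqref{eq:Lambda} as $\sum e_jz^{2j}$, so that
\[
e_1=S_2,\qquad e_2=\frac{S_4}{12}-\frac{S_2^2}{2},\qquad e_3=\frac{S_6}{360}-\frac{S_2S_4}{12}+\frac{S_2^3}{6}.
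\]
Then \eqref{eq:R} gives
\[
R_{2,0}=-\frac1{240}+\frac{139}{2160}e_1-\frac{41}{72}e_2+\frac{35}{12}e_3+Ce_1^2+\frac{29}{4}e_1e_2+\frac{21}{5}e_1^3
\]
for some rational number $C$. By Euler's formula, a filling multi-geodesic has at least three intersection points. The equation $a_{2,0}(2)=0$ determines $C$ and gives \eqref{eq:genus2}.
\end{proof}

For example, \eqref{eq:genus2} yields $a_{2,0}(k)=0,\ 0,\ \frac{15}4,\ \frac{823}{16},\ \frac{1959}5$ for $k=1,\dots,5$. The value $\frac{15}{4}=\frac{45}{12}$ agrees with the count of $45$ rooted four-valent maps of genus two with one face.

\begin{proof}[Proof of Corollary \ref{cor:wp}]
Put $q=e^{-\lambda}$. Then $\lambda^{2j}S_{2j}$ is a Riemann sum for $\int_0^\infty x^{2j-1}(e^x-1)^{-1}dx$, so it tends to $(2j-1)!\,\zeta(2j)$. Substitute $z=\lambda s$ in \eqref{eq:Lambda} and divide by $\lambda^2$. Coefficient by coefficient, the right side tends to $\frac{s^2}{2}\bigl(1-\frac{\sin\pi s}{\pi s}\bigr)$. Hence, for $d\ge2$,
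\[
\lambda^{2d-2}\Lambda(b^{2d})\to(-1)^d\,4^d\,d\,\pi^{2d-2}.
\]
Only the terms of top degree in \eqref{eq:R} survive in the limit. By Theorem \ref{thm:norbury}(4), the limit is
\[
2^{3-2g-n}\sum_{m\ge0}\frac1{m!}\sum_{d_1,\dots,d_m\ge2}\ \int_{\overline{\MM}_{g,n+m}}\ \prod_{i=1}^m\frac{(-1)^{d_i}(2\pi^2)^{d_i-1}}{(d_i-1)!}\,\psi_{n+i}^{d_i}.
\]
The double sum is the formula of Kaufmann, Manin and Zagier for $V_{g,n}$ \cite{KMZ}.
\end{proof}

\section{Surfaces with boundary}\label{sec:boundary}

The same argument counts systems that contain arcs. This extends the Touchard--Riordan formula from the disk to surfaces of any genus.

\begin{Cor}\label{cor:boundary}
Let $\Sigma$ have genus $g$ and $n\ge1$ boundary circles, with $d_i\ge1$ legs on the $i$-th circle. Let $W_g(d_1,\dots,d_n)$ be the sum of $q^{k(\gamma)}$ over the $\Mod(\Sigma)$-orbits of filling curve systems. Then $W_g$ is the genus $g$ part of the connected correlator of $\operatorname{tr}M^{d_1},\dots,\operatorname{tr}M^{d_n}$ in the formal Hermitian matrix model with potential \eqref{eq:V}. If $2g-2+n>0$ and all the $d_i$ are even, then
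\begin{equation}
W_g=\frac{(1-q)^{-\sum d_i/2}}{\varphi^{6g-6+3n}}\sum_{c_1,\dots,c_n}\ \prod_{i=1}^nc_i\binom{d_i}{(d_i-c_i)/2}\sum_{m=0}^{3g-3+n}\frac1{m!}\,\Lambda^m\,\NN_{g,n+m}(c_1,\dots,c_n,b_1,\dots,b_m),
\end{equation}
where $c_i$ runs over $2,4,\dots,d_i$.
\end{Cor}

\begin{proof}
Sum Theorem \ref{thm:identity} over the orbits of cellular profiles, whose stabilizers are now trivial. Collapse the $i$-th boundary circle to a rooted vertex of degree $d_i$. Then $W_g$ is the total weight of the maps of genus $g$ with these $n$ rooted vertices, where every other vertex of degree $d$ has weight $t_d$. This is the Feynman expansion that defines the correlator.

For the formula, repeat the proof of Theorem \ref{thm:main}. Rescaling now produces the factor $(1-q)^{-\sum d_i/2}$. In the dual map, a face of degree $c_i$ after pruning comes from a rooted face of degree $d_i$ in $c_i\binom{d_i}{(d_i-c_i)/2}$ ways. The rest of the computation is unchanged, with $(c_1,\dots,c_n)$ in place of $0^n$.
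\end{proof}

\end{document}
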